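\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{defn}{Definition}

\title{Finite-dimensional complemented subspaces of $C^2(\T^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite-dimensional normed space is isomorphic to a complemented subspace of $C^2(\T^2)$, with absolute constants. Hence the dual of $C^2(\T^2)$ has no finite cotype and fails Grothendieck's theorem. This answers the cotype problem for spaces of smooth functions in the negative, already for two derivatives in two variables. The main tool is an approximate martingale formed by averages of mixed derivatives over a tree of slightly sheared squares. We also show that the spaces $W^{2,\infty}(\T^d)$, $d\geq 2$, are all isomorphic to Johnson's universal conjugate space.
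\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

We study the following property for spaces of smooth functions.

\begin{defn}
A Banach space $X$ is locally universal if there is a constant $C$ such that for every finite-dimensional normed space $E$ there are operators $J:E\to X$ and $R:X\to E$ with
\[RJ=\mathrm{id}_E,\qquad \|R\|\,\|J\|\leq C.\]
\end{defn}

The dual of such a space contains the spaces $\ell^\infty_m$ uniformly, so it has no finite cotype. At the other extreme, the dual of $C(K)$ has cotype $2$ and satisfies Grothendieck's theorem, and Bourgain \cite{Bdisc} proved the same for the disc algebra. The spaces $C^k(\T^d)$, $k\geq1$, $d\geq2$, are isomorphic neither to $C(K)$-spaces (Henkin \cite{Hen}; see \cite{Kis,KP,Tse} for stronger results) nor to the disc algebra (Pe\l czy\'nski \cite{Pel}). Still, Bourgain \cite{Bwc,Bdp} showed that they too have the Dunford--Pettis property and weakly sequentially complete duals.

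The question whether these duals have finite cotype is usually attributed to Bourgain. For $k=1$ it is equivalent to the long-standing cotype problem for the Lipschitz-free space over $\R^d$, see \cite{NS,GG}. We know of no published answer for any $k\geq1$, $d\geq2$. The closest recent results are positive: quotients of $L^1$ by subsequences of the Haar system, and transportation cost spaces on diamond and Laakso graphs, have cotype $2$ \cite{DKOS,Laa}. We show that $C^2(\T^2)$ is locally universal, so the answer is negative for this space.

In Section 1 we show how to replace integrals of mixed derivatives by averages over small sheared squares, on which the pure second derivatives of given functions can be removed. In Section 2 we encode an arbitrary finite-dimensional normed space by functions whose mixed derivative vanishes outside a fixed set $G$. Section 3 contains the central step: a weight which vanishes exactly on $G$ and preserves the mean of the mixed derivative, at the price of a small shear. In Section 4 we iterate this step and prove the main result, Theorem \ref{main}. The repeated insertion of scaled copies is borrowed from the laminate constructions of Conti, Faraco and Maggi \cite{CFM}; see also Kirchheim and Kristensen \cite{KK}. Section 5 gives the consequences for cotype, for Zolotarev's metric and for the isomorphic type of $W^{2,\infty}$. Section 6 describes the limits of the method.

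\section{Windows and related lemmas}

Scalars are real until the end of the proof of Theorem \ref{main}. Let $Q=[0,1]^2$, with points $z=(x,y)$. We write $\D$ for the smooth functions with compact support in the interior of $Q$, and $C^2(Q)$ for the restrictions to $Q$ of $C^2$ functions on the plane. Put
\[[u]=\sup_Q|D^2u|,\qquad M(u)=\int_Q u_{xy},\]
where matrices carry the Euclidean operator norm. Thus $|M(u)|\leq[u]$, and $[\cdot]$ is a norm on $\D$.

\begin{deff}
A window of slope $\theta$ is a map $\Phi(x,y)=z_0+r(x,y+\theta x)$ with $r>0$ and $\Phi(Q)\subset Q$. For $u\in C^2(Q)$ and $w\in\D$ we put
\[u_\Phi=r^{-2}\,u\circ\Phi,\qquad w^\Phi=r^2\,w\circ\Phi^{-1},\]
where $w^\Phi$ is extended by zero outside $\Phi(Q)$.
\end{deff}

Compositions of windows are windows, and the slopes add. By the chain rule, $[u_\Phi]\leq(1+|\theta|)^2[u]$, $[w^\Phi]\leq(1+|\theta|)^2[w]$, and
\begin{equation}\label{mean}
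M(u_\Phi)=\frac1{|\Phi(Q)|}\int_{\Phi(Q)}(u_{xy}+\theta u_{yy}).
\end{equation}
Our first lemma is a form of the classical weak continuity of the Jacobian.

\begin{lem}\label{osc}
Let $\chi\in L^1(Q)$, let $h$ be a bounded measurable $1$-periodic function of mean zero, and let $g$ be smooth and $\Z^2$-periodic. Then the integrals
\[\int_Q\chi\, h(nx)u_{xy},\qquad\int_Q\chi\, h(ny)u_{xy},\qquad\int_Q\chi\,\big(g_y(nz)u_{xy}-g_x(nz)u_{yy}\big)\]
tend to $0$ as $n\to\infty$, uniformly for $[u]\leq1$.
\end{lem}

\textit{Proof.} Each integral has the form $\pm\int\chi\det(\nabla F_n,\nabla f)$. Here $F_n(z)=F(nz)/n$, the periodic Lipschitz function $F$ is either $g$ or a primitive of $h$, and $f$ is $u_x$ in the first case and $u_y$ in the others. The determinants are uniformly bounded, so by density we may assume that $\chi\in\D$. Since $\int\det(\nabla(\chi F_n),\nabla f)=0$,
\[\int\chi\det(\nabla F_n,\nabla f)=-\int F_n\det(\nabla\chi,\nabla f)=O(1/n).\tag*{$\square$}\]

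\begin{lem}\label{flat}
For every $\delta>0$ there are windows $\Xi_1,\dots,\Xi_m$ of slope $0$ with disjoint images, and functions $f_1,f_2\in\D$ with $[f_1],[f_2]\leq2$, such that
\[D^2f_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad D^2f_2=\begin{pmatrix}0&0\\0&1\end{pmatrix}\quad\text{on every }\Xi_k(Q)\]
and
\[\Big|M(u)-\frac1m\sum_{k=1}^mM(u_{\Xi_k})\Big|\leq\delta[u]\quad\text{for all }u\in C^2(Q).\]
\end{lem}

\textit{Proof.} Let $\eta=\delta/22$. Take a smooth $1$-periodic $f$ with $|f''|\leq1$ and $f''=1$ on $F=[0,\frac13]+\Z$. Take $\chi\in\D$ with $0\leq\chi\leq1$, equal to $1$ near a concentric square $Q'$ with $|Q\setminus Q'|<\eta$. Put
\[f_1=n_1^{-2}\chi f(n_1x),\quad f_2=n_2^{-2}\chi f(n_2y),\quad D=\{z\in Q':n_1x\in F,\ n_2y\in F\}.\]
The Hessians have the required values on $D$, and $[f_1],[f_2]\leq2$ for large $n_1,n_2$. Apply Lemma \ref{osc} twice with $h=3\cdot\mathbf 1_F-1$, choosing first $n_1$ and then $n_2$. This gives
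\[\Big|\int_{Q'}u_{xy}-9\int_Du_{xy}\Big|\leq\eta[u].\]
The set $D$ is a finite union of rectangles. It contains a union $D'$ of disjoint congruent closed squares $\Xi_k(Q)$ with $|D\setminus D'|<\eta$. Then $|M(u)-9\int_{D'}u_{xy}|\leq11\eta[u]$. For $u=xy$ this gives $\big|1-9|D'|\big|\leq11\eta$. Therefore $M(u)$ differs from the average of $u_{xy}$ over $D'$ by at most $22\eta[u]$. \hfill$\square$

\begin{lem}\label{disc}
Let $U$ be an open subset of the interior of $Q$ and let $\theta:U\to[-1,1]$ be continuous. Let $\mathcal P$ be a finite set of bounded continuous functions on $U$, let $\mathcal W\subset\D$ be a finite-dimensional subspace, and let $\delta>0$. Then there are finitely many points $z_i\in U$, windows $\Phi_i$ of slopes $\theta(z_i)$ with disjoint images in $U$, numbers $\lambda_i>0$ with $\sum\lambda_i\leq1$, and a linear map $\mathcal W\ni w\mapsto\widetilde w\in\D$, with the following properties.

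(i) For $\rho\in\mathcal P$ and $u\in C^2(Q)$,
\[\Big|\sum_i\lambda_i\rho(z_i)-\int_U\rho\Big|\leq\delta,\qquad
\Big|\sum_i\lambda_i\rho(z_i)M(u_{\Phi_i})-\int_U\rho\,(u_{xy}+\theta u_{yy})\Big|\leq\delta[u].\]

(ii) $\widetilde w-w$ has compact support in $U$, and $[\widetilde w]\leq65[w]$.

(iii) On $\Phi_i(Q)$,
\[\big|D^2\widetilde w-(w_{xy}+\theta w_{yy})(z_i)\,D^2\big(xy-\theta(z_i)x^2\big)\big|\leq\delta[w].\]
\end{lem}

\textit{Proof.} Fix a small $\eta\in(0,\delta)$. By the Vitali covering theorem there are finitely many windows $\Psi_l$, with $\Psi_l(0)=\zeta_l\in U$ and slope $\theta(\zeta_l)$, whose images are disjoint subsets of $U$ covering $U$ up to measure $\eta$. We take them so small that $\theta$, all $\rho\in\mathcal P$, and all $D^2w$ with $w\in\mathcal W$, $[w]\leq1$, oscillate by at most $\eta$ on each image. Apply Lemma \ref{flat} with $\eta$ in place of $\delta$. For $i=(l,k)$ put
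\[\Phi_i=\Psi_l\circ\Xi_k,\qquad z_i=\zeta_l,\qquad\lambda_i=|\Psi_l(Q)|/m.\]
The mean of $M(u_{\Phi_{(l,k)}})$ over $k$ differs from $M(u_{\Psi_l})$ by at most $4\eta[u]$. By \eqref{mean}, both inequalities in (i) hold with a multiple of $\eta$, depending only on $\mathcal P$, in place of $\delta$. So (i) holds for small $\eta$.

Let $s_l(w),t_l(w)$ be the diagonal entries of $D^2w_{\Psi_l}(0)$. They are linear in $w$ and bounded by $4[w]$. Define
\[\widetilde w=w-\sum_l\big(s_l(w)f_1+t_l(w)f_2\big)^{\Psi_l}.\]
The summands have disjoint supports and norms at most $64[w]$, which gives (ii). In the coordinates of $\Psi_l$, the correction cancels the diagonal of $D^2w_{\Psi_l}(0)$ on every $\Xi_k(Q)$. What remains of this matrix is $(w_{xy}+\theta w_{yy})(\zeta_l)D^2(xy)$. Returning to the original coordinates turns $D^2(xy)$ into $D^2(xy-\theta(\zeta_l)x^2)$. Since $|D^2w-D^2w(\zeta_l)|\leq\eta[w]$ on $\Psi_l(Q)$, we obtain (iii). \hfill$\square$

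\section{Circulations and mixed derivatives}

Every nonzero finite-dimensional normed space is $2$-isomorphic to a subspace $E\subset\ell^\infty_N$ which is spanned by rational vectors and on which no coordinate vanishes identically. To see this, approximate a finite net in the dual sphere by nonzero rational functionals. We fix such an $E$. We write $|v|$ for the norm of $\ell^\infty_N$ and $E^\perp$ for the orthogonal complement of $E$ in $\R^N$.

Our graphs are directed and may have loops and multiple edges. An edge $e$ goes from $e^-$ to $e^+$. A family of numbers $(m_e)$ is a circulation if $\sum_{e^-=a}m_e=\sum_{e^+=a}m_e$ for every vertex $a$. The graph below is a variant of de Bruijn's dual of a multigrid \cite{dB}. The idea that periodic graphs can carry general norms is known from the homogenization of surface energies, cf.\ \cite{BK}.

\begin{lem}\label{graph}
There is a finite graph whose edges have labels $j(e)\in\{1,\dots,N\}$ and weights $c_e>0$ such that

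(i) $\sum_{j(e)=j}c_e=1$ for each $j$;

(ii) for each $v\in E$, the numbers $c_ev_{j(e)}$ form a circulation;

(iii) for each $\ell\in E^\perp$ there is a function $\pi$ on the vertices with $\pi(e^+)-\pi(e^-)=\ell_{j(e)}$ for all $e$.
\end{lem}

\textit{Proof.} The group $\Lambda=E\cap\Z^N$ is a lattice in $E$. Take a smooth $\rho\geq0$ on $\R^N$ which is invariant under translations by $E$ and supported within bounded distance of $E$. It has compact support in $\R^N/\Lambda$, and we normalize its integral over this quotient to be $1$.

The vertices are the cubes $k+[0,1]^N$, $k\in\Z^N$, taken modulo $\Lambda$. From each cube we draw an edge with label $j$ to the next cube in the $j$-th direction. Its weight is the integral of $\rho$ over the common face. We keep only the finitely many edges of positive weight, and their endpoints.

For $v\in E$ the vector field $\rho v$ has divergence zero, so the divergence theorem on a cube gives (ii). For (iii) take $\pi(k)=\ell\cdot k$, which is well defined modulo $\Lambda$. Finally, let $H_j(s)$ be the integral of $\rho$ over $\{t\in\R^N:t_j\in s+\Z\}/\Lambda$. Translation by a vector $v\in E$ with $v_j=s$ shows that $H_j(s)=H_j(0)$. Since $\int_0^1H_j=1$, we get $H_j(0)=1$, which is (i). \hfill$\square$

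\begin{lem}\label{cell}
There is an absolute constant $C_0$ with the following property. There are finitely many disjoint closed intervals $X_\alpha\subset(0,1)$, a union $G$ of some of the rectangles $X_\alpha\times X_\beta$, probability densities $\varphi_1,\dots,\varphi_N$ supported in $G$, and a linear map $E\ni v\mapsto w_v\in\D$ such that

(i) $[w_v]\leq C_0|v|$, the function $\partial_{xy}w_v$ vanishes outside $G$, and $\int\varphi_j\,\partial_{xy}w_v=v_j$ for all $j$;

(ii) for each $\ell\in E^\perp$ there are functions $h_1,h_2$ of mean zero on $[0,1]$, constant on each $X_\alpha$ and on the complement of their union, such that
\[\psi_\ell(x,y):=h_1(x)+h_2(y)\quad\text{equals}\quad\sum_j\ell_j\varphi_j\quad\text{on }G.\]
\end{lem}

\textit{Proof.} We use one interval for each vertex and one for each edge of the graph of Lemma \ref{graph}. Fix the vertex intervals $X_a$ first. Then choose edge intervals of lengths $|X_e|=\kappa c_e^{1/2}$, with $\kappa>0$ small. Let $G$ be the union of the rectangles
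\[X_e\times X_e,\qquad X_{e^-}\times X_e,\qquad X_e\times X_{e^+},\qquad X_a\times X_a,\]
and put $\varphi_j=\kappa^{-2}\sum_{j(e)=j}\mathbf 1_{X_e\times X_e}$. By Lemma \ref{graph}(i), $\int\varphi_j=1$.

Fix a smooth nondecreasing function $b$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $b_\alpha(x)=b((x-\min X_\alpha)/|X_\alpha|)$. For $v\in E$ put $m_e=\kappa^2c_ev_{j(e)}$ and $m_a=\sum_{e^-=a}m_e=\sum_{e^+=a}m_e$. Define
\[w_v=\sum_em_e\big(b_e(x)b_e(y)-b_{e^-}(x)b_e(y)-b_e(x)b_{e^+}(y)\big)+\sum_am_ab_a(x)b_a(y).\]
This function vanishes near the sides $x=0$ and $y=0$. The two formulas for $m_a$ show that it vanishes near the other two sides, so $w_v\in\D$. Its mixed derivative is supported in $G$ and has integral $m_e$ over $X_e\times X_e$. Hence $\int\varphi_j\,\partial_{xy}w_v=v_j$.

Consider the terms of $D^2w_v$ in which both derivatives fall on functions $b_e$. Each is bounded by an absolute multiple of $|m_e||X_e|^{-2}\leq|v|$. At a given point such terms are nonzero for at most two edges, because the intervals $X_e$ are disjoint. The sum of all other terms is at most $\kappa|v|$ times a constant independent of $\kappa$. So (i) holds for small $\kappa$.

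For (ii), take $\pi$ from Lemma \ref{graph}(iii) and set
\[\kappa^2h_1=\begin{cases}\pi(a)&\text{on }X_a,\\ \pi(e^+)&\text{on }X_e,\end{cases}\qquad
\kappa^2h_2=\begin{cases}-\pi(a)&\text{on }X_a,\\ -\pi(e^-)&\text{on }X_e.\end{cases}\]
Choose the values outside the intervals so that both means vanish. Then $\psi_\ell=\kappa^{-2}\ell_{j(e)}$ on $X_e\times X_e$, and $\psi_\ell=0$ on the other three kinds of rectangles in $G$. \hfill$\square$

\section{One step of the construction}

If $u$ is periodic and $u_{xy}=0$ outside $G$, then $\int\psi_\ell u_{xy}=0$, so the vector $(\int\varphi_ju_{xy})_j$ lies in $E$. Thus $E$ is well complemented in the space of such functions. We will use martingale convergence to make an arbitrary $C^2$ function behave in this way on most windows of a tree. For this we need a weight which is positive outside $G$, vanishes on $G$, and preserves the mean of the mixed derivative. A weight $h_1(x)+h_2(y)\geq0$ cannot do this, since its zero set is a product set. We therefore perturb such a weight by a Jacobian term of size $\varepsilon$.

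From now on the constants in $O(\cdot)$ and $\lesssim$ may depend on $E$ and on objects fixed before $\varepsilon$. They never depend on $\varepsilon$, $u$ or $v$. Put $C_1=65C_0$.

\begin{thm}\label{step}
For every sufficiently small $\varepsilon>0$ there are finitely many windows $\Phi_i$ with disjoint images and slopes $\theta_i\in[-1,1]$, numbers $p_i>0$ with $\sum p_i=1$, functionals $\gamma_i\in E^*$, and linear maps $J:E\to\D$, $R:C^2(Q)\to\ell^\infty_N$ with the following properties.

(i) $[Jv]\leq C_1|v|$, $|Ru|\leq2[u]$ and $RJv=v$. Moreover, $R$ vanishes on polynomials of degree at most $2$ and on smooth functions supported in $\bigcup_i\Phi_i(Q)$.

(ii) $D^2Jv=\gamma_i(v)D^2(xy)+O(\varepsilon^2)|v|$ on $\Phi_i(Q)$.

(iii) $|\theta_i|+\|\gamma_i\|\lesssim\varepsilon$ and $|\sum p_i\theta_i|+\|\sum p_i\gamma_i\|\lesssim\varepsilon^2$.

(iv) $|M(u)-\sum p_iM(u_{\Phi_i})|\lesssim\varepsilon^2[u]$.

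(v) With $V(u)=\sum p_i\big(M(u_{\Phi_i})-M(u)\big)^2$, we have
\[\dist(Ru,E)\lesssim\varepsilon^{-1/2}V(u)^{1/2}+\varepsilon[u].\]
\end{thm}

\textit{Proof.} Let $X=\bigcup X_\alpha$ and
\[\omega_0(x,y)=\frac{\mathbf 1_{X^c}(x)+\mathbf 1_{X^c}(y)}{2(1-|X|)}.\]
This function vanishes on $X\times X$ and is at least $\frac12$ elsewhere. Also, $\omega_0-1$ is a sum of two functions of one variable, each of mean zero. The sets $G$ and $W=(X\times X)\setminus G$ are disjoint and compact. Fix $g\in\D$ with $g=0$ near $G$ and $g=y$ near $W$. Define
\[\omega=\omega_0+\varepsilon g_y\quad\text{on }Q,\qquad\theta=-\varepsilon g_x/\omega\quad\text{on }Q\setminus G.\]
Then $\omega=0$ on $G$ and $\omega=\varepsilon$ on $W$. For small $\varepsilon$ we have $\omega\geq\frac14$ outside $X\times X$. Since $g_x=0$ on $X\times X$, it follows that
\begin{equation}\label{size}
\omega\geq\varepsilon\quad\text{and}\quad|\theta|\lesssim\varepsilon\qquad\text{on }Q\setminus G.
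\end{equation}
Furthermore,
\begin{equation}\label{moments}
\int_{Q\setminus G}\omega=1,\qquad\int_{Q\setminus G}\omega\theta=0,\qquad\int_{Q\setminus G}\omega\theta\,\partial_{yy}w_v=0.
\end{equation}
The first two equalities hold because $g$ has compact support. The third integral equals $-\varepsilon\int g_x\partial_{yy}w_v=-\varepsilon\int g_y\partial_{xy}w_v$, and the last integrand vanishes identically.

Fix bases of $E$ and $E^\perp$. Below, $\ell$ runs through the basis of $E^\perp$. Extend all functions periodically and write $\omega^n(z)=\omega(nz)$, and similarly $\theta^n,\varphi_j^n,\psi_\ell^n$. Put $w_v^n(z)=n^{-2}w_v(nz)$ for $z\in Q$, so that $w^n_v\in\D$. Let $G_n=\{z\in Q:nz\in G+\Z^2\}$. Let $U$ be the interior of $Q\setminus G_n$, with the finitely many lines removed on which $nx$ or $ny$ is an endpoint of some $X_\alpha$ modulo $1$. The functions $\omega^n,\theta^n,\psi^n_\ell$ are continuous on $U$, and
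\[\int_U\omega^n(u_{xy}+\theta^nu_{yy})=\int_Q\omega_0(nz)u_{xy}+\varepsilon\int_Q\big(g_y(nz)u_{xy}-g_x(nz)u_{yy}\big).\]
By Lemma \ref{osc} we can fix $n$ so large that, for all $u$,
\begin{equation}\label{hom}
\Big|\int_U\omega^n(u_{xy}+\theta^nu_{yy})-M(u)\Big|\leq\varepsilon^2[u],\qquad\Big|\int_Q\psi^n_\ell u_{xy}\Big|\leq\varepsilon^2[u].
\end{equation}

Apply Lemma \ref{disc} to $U$, $\theta^n$, $\mathcal W=\{w^n_v:v\in E\}$ and $\delta=\varepsilon^2$. Let $\mathcal P$ consist of $\omega^n$, $\omega^n\theta^n$, the functions $\psi^n_\ell$, and the functions $\omega^n\theta^n\partial_{yy}w_v^n$ for $v$ in the basis of $E$. By \eqref{moments}, $Z:=\sum\lambda_i\omega^n(z_i)=1+O(\varepsilon^2)$. Define
\[p_i=\frac{\lambda_i\omega^n(z_i)}Z,\qquad\theta_i=\theta^n(z_i),\qquad\gamma_i(v)=\theta_i\,\partial_{yy}w^n_v(z_i),\]
\[Jv=\widetilde{w^n_v},\qquad(Ru)_j=\int_Q\varphi_j^nu_{xy}-M(u).\]

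The functions $\varphi^n_j$ are probability densities supported in $G_n$. Hence $|Ru|\leq2[u]$, and $R$ vanishes on polynomials of degree at most $2$. Since $M=0$ on $\D$, the map $R$ also vanishes on smooth functions with compact support in $U$. Together with Lemmas \ref{disc}(ii) and \ref{cell}(i), this proves (i).

Property (ii) follows from Lemma \ref{disc}(iii), because $\partial_{xy}w_v^n=0$ on $U$ and $|\theta_i\gamma_i(v)|\lesssim\varepsilon^2|v|$. Property (iii) follows from \eqref{size}, \eqref{moments} and the first inequality of Lemma \ref{disc}(i). The second inequality of that part, with $\rho=\omega^n$, gives (iv) in view of \eqref{hom}.

It remains to prove (v). We use in turn Lemma \ref{cell}(ii), then \eqref{hom} together with $\int_Q\psi^n_\ell=0$, then \eqref{size}, and finally Lemma \ref{disc}(i):
\[\begin{aligned}
\ell\cdot Ru&=\int_{G_n}\psi^n_\ell\,\big(u_{xy}-M(u)\big)\\
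&=-\int_U\psi^n_\ell\,\big(u_{xy}-M(u)\big)+O(\varepsilon^2)[u]\\
&=-\int_U\psi^n_\ell\,\big(u_{xy}+\theta^nu_{yy}-M(u)\big)+O(\varepsilon)[u]\\
&=-\sum_i\lambda_i\psi^n_\ell(z_i)\big(M(u_{\Phi_i})-M(u)\big)+O(\varepsilon)[u].
\end{aligned}\]
We have $\sum\lambda_i\leq1$, and $\lambda_i\leq2p_i/\varepsilon$ by \eqref{size}. By the Cauchy--Schwarz inequality the last sum is $O(\varepsilon^{-1/2})V(u)^{1/2}$. Since $\dist(Ru,E)\lesssim\max_\ell|\ell\cdot Ru|$, this proves (v). \hfill$\square$

\section{The complementation result}

Suppose that we repeat the above step $S$ times. By (iv), the variances $V$ have mean of order at most $1/S$, so (v) becomes useful when $S\gg\varepsilon^{-1}$. By (iii), the accumulated shears stay small with high probability as long as $S\ll\varepsilon^{-2}$. We choose $S$ between these two thresholds.

\begin{thm}\label{main}
There is an absolute constant $C$ such that for every finite-dimensional normed space $E$ there are linear maps $J_E:E\to\D$ and $R_E:C^2(Q)\to E$ with
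\[R_EJ_E=\mathrm{id}_E,\qquad[J_Ev]\leq C\|v\|,\qquad\|R_Eu\|\leq C[u].\]
The vector $R_Eu$ depends only on the values of $u$ on a fixed finite subset of $Q$. In particular, $C^2(\T^2)$ is locally universal. This holds for both real and complex scalars.
\end{thm}

\textit{Proof.} We first consider real scalars, and may assume that $E\subset\ell^\infty_N$ is as in Section 2. Apply Theorem \ref{step} and let $S=\lceil\varepsilon^{-3/2}\rceil$. For a word $\bi=(i_1,\dots,i_s)$, $s\geq0$, put
\[\Phi_\bi=\Phi_{i_1}\circ\dots\circ\Phi_{i_s},\quad Q_\bi=\Phi_\bi(Q),\quad p_\bi=p_{i_1}\cdots p_{i_s},\quad\Theta_\bi=\theta_{i_1}+\dots+\theta_{i_s}.\]
Write $u_\bi=u_{\Phi_\bi}$ and $J_\bi v=(Jv)^{\Phi_\bi}$. The sets $Q_\bi$ and $Q_\bj$ are disjoint unless one of the words is a prefix of the other. Define a linear map $A_\bi$ from $E$ to symmetric matrices by
\[A_\bi v=\sum_{l=1}^s\gamma_{i_l}(v)\,D^2\big(xy-\Theta_{(i_1,\dots,i_{l-1})}x^2\big).\]
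Call $\bi$ good if $|\Theta_\bj|\leq1$ and $\|A_\bj\|\leq1$ for all its prefixes $\bj$, including $\bi$ itself. Let $\mathcal G$ be the set of good words of length less than $S$. Define
\[\mathbf Jv=\sum_{\bi\in\mathcal G}J_\bi v,\qquad\mathbf Ru=\frac1S\sum_{\bi\in\mathcal G}p_\bi\,Ru_\bi.\]
Since $\sum_{\mathcal G}p_\bi\leq S$ and $[u_\bi]\leq4[u]$ for good $\bi$, we have $|\mathbf Ru|\leq8[u]$. In the four claims below, (i)--(v) refer to Theorem \ref{step}.

\medskip
\textit{Claim 1.} $S^{-1}\sum_{\mathcal G}p_\bi=1-O(\varepsilon^{1/2})$.

Choose letters $i_1,i_2,\dots$ independently with probabilities $p_i$. Let $\tau$ be the least $s$ for which $(i_1,\dots,i_s)\notin\mathcal G$. Then $\tau\leq S$ and $\E\tau=\sum_{\mathcal G}p_\bi$. Let $Y_s$ be the pair $(\Theta,A)$ evaluated at the prefix of length $\min(s,\tau)$. It takes values in a finite-dimensional space independent of $\varepsilon$, on which we fix a Euclidean norm.

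Before time $\tau$ we have $|\Theta|\leq1$. So by (iii) the increments of $Y$ are $O(\varepsilon)$, and their conditional expectations are $O(\varepsilon^2)$. Orthogonality of martingale differences gives
\[\E|Y_S|^2\lesssim S\varepsilon^2+S^2\varepsilon^4\lesssim\varepsilon^{1/2}.\]
If $\tau<S$, then $|Y_S|\gtrsim1$. Hence $\mathbb P(\tau<S)\lesssim\varepsilon^{1/2}$, and the claim follows.

\medskip
\textit{Claim 2.} $[\mathbf Jv]\leq(4C_1+2)|v|$ for small $\varepsilon$.

For $\bi\in\mathcal G$ let $F_\bi$ be the sum of $J_\bj v$ over the proper prefixes $\bj$ of $\bi$. Apply (ii) in the coordinates of each $\Phi_\bj$ and add. As $S\varepsilon^2\lesssim\varepsilon^{1/2}$, we obtain
\begin{equation}\label{anc}
D^2F_\bi=A_\bi v+O(\varepsilon^{1/2})|v|\qquad\text{on }Q_\bi.
\end{equation}
Given $z\in Q$, let $\bi$ be the longest word in $\mathcal G$ with $z\in Q_\bi$. Then $D^2\mathbf Jv(z)=D^2F_\bi(z)+D^2J_\bi v(z)$. The claim follows from \eqref{anc}, $\|A_\bi\|\leq1$ and $[J_\bi v]\leq4C_1|v|$.

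\medskip
\textit{Claim 3.} $|\mathbf R\mathbf Jv-v|\lesssim\varepsilon^{1/2}|v|$.

For $\bi\in\mathcal G$, the function $(\mathbf Jv)_\bi$ is the sum of $(F_\bi)_\bi$, of $Jv$, and of a smooth function supported in $\bigcup_i\Phi_i(Q)$. By \eqref{anc}, the first summand differs from a quadratic polynomial by $O(\varepsilon^{1/2})|v|$ in the seminorm $[\cdot]$. So (i) gives $R(\mathbf Jv)_\bi=v+O(\varepsilon^{1/2})|v|$. Now average and use Claim 1.

\medskip
\textit{Claim 4.} $\dist(\mathbf Ru,E)\lesssim\varepsilon^{1/4}[u]$.

Let $[u]\leq1$ and $M_\bi=M(u_\bi)$. Good words and their one-letter extensions have slopes at most $2$ in absolute value, so $|M_\bi|\leq3$ for them by \eqref{mean}. For $\bi\in\mathcal G$, property (iv) gives
\[\begin{aligned}
V(u_\bi)&=\sum_ip_iM_{\bi i}^2-M_\bi^2-2M_\bi\Big(\sum_ip_iM_{\bi i}-M_\bi\Big)\\
&=\sum_ip_iM_{\bi i}^2-M_\bi^2+O(\varepsilon^2).
\end{aligned}\]
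Multiply by $p_\bi$ and sum over $\mathcal G$. The squares telescope:
\[\sum_{\bi\in\mathcal G}p_\bi V(u_\bi)=\E M_{(i_1,\dots,i_\tau)}^2-M(u)^2+O(S\varepsilon^2)\lesssim1.\]
The distance to $E$ is a seminorm. By (v) and the Cauchy--Schwarz inequality,
\[\dist(\mathbf Ru,E)\lesssim\varepsilon^{-1/2}\Big(\frac1S\sum_{\bi\in\mathcal G}p_\bi V(u_\bi)\Big)^{1/2}+\varepsilon\lesssim(\varepsilon S)^{-1/2}+\varepsilon\lesssim\varepsilon^{1/4}.\]

\medskip
To finish, let $P$ be a projection of $\ell^\infty_N$ onto $E$, fixed before $\varepsilon$. We have $|P\xi-\xi|\leq(1+\|P\|)\dist(\xi,E)$. By Claims 3 and 4, for small $\varepsilon$,
\[|P\mathbf Ru|\leq9[u],\qquad\|P\mathbf R\mathbf J-\mathrm{id}_E\|\leq\tfrac12.\]
The maps $J_E=\mathbf J$ and $R_E=(P\mathbf R\mathbf J)^{-1}P\mathbf R$ satisfy $R_EJ_E=\mathrm{id}_E$. Their norms are at most $4C_1+2$ and $18$. The integral of a mixed derivative over a rectangle with sides parallel to the axes is an alternating sum of four values. Hence $R$, $\mathbf R$ and $R_E$ are finite combinations of point evaluations.

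For complex $E$, apply the real case to the underlying real space. The maps
\[v\mapsto J_Ev-\mathrm iJ_E(\mathrm iv),\qquad u_1+\mathrm iu_2\mapsto\tfrac12(R_Eu_1+\mathrm iR_Eu_2)\]
are complex linear, and their composition is the identity.

Finally, identify $\T^2$ with $\R^2/\Z^2$. Functions in $\D$ extend periodically, and their $C^2$ norm is at most an absolute multiple of $[\cdot]$. So $C^2(\T^2)$ is locally universal. \hfill$\square$

\section{Cotype and isomorphisms}

\begin{cor}\label{cotype}
Let $k=2$ and $d\geq2$, or $k\geq3$ and $d\geq3$. Then $C^k(\T^d)$ is locally universal and its dual has no finite cotype. There are bounded operators $C^k(\T^d)^*\to\ell^2$ and $C^k(\T^d)\to\ell^1$ which are not $2$-summing.
\end{cor}

\textit{Proof.} Functions of fewer variables form a complemented subspace. For local universality it therefore suffices to recall the standard fact that $C^2(\T^2)$ embeds complementably in $C^k(\T^3)$. Take a smooth compactly supported function $\phi$ on $\R^2$ with integral $1$, and a smooth cutoff $\chi$ supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$. Let $F(z,t)=\int u(z+t\zeta)\phi(\zeta)\,d\zeta$. Moving derivatives onto $\phi$ shows that the derivatives of $F$ of order $2+j$ are bounded by $C_j|t|^{-j}\|u\|_{C^2}$. Hence $u\mapsto\chi(t)t^{k-2}F/(k-2)!$ is bounded from $C^2(\T^2)$ to $C^k(\T^3)$, first on smooth functions and then by density. A left inverse is given by $\partial_t^{k-2}$ at $t=0$.

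Take $E=\ell^1_m$ in the definition of local universality. Then the dual contains $\ell^\infty_m$ uniformly, which excludes finite cotype. The identity of an $m$-dimensional space has $2$-summing norm $m^{1/2}$. The choices $E=\ell^2_m$ and $E=\ell^1_m$ therefore give uniformly bounded operators of the two required kinds with unbounded $2$-summing norms. The closed graph theorem completes the proof. \hfill$\square$

\medskip
Zolotarev's second order distance between compactly supported probability measures on the plane with a common barycentre is
\[\zeta_2(\mu,\nu)=\sup\Big\{\int u\,d(\mu-\nu):u\in C^2(\R^2),\ |D^2u|\leq1\Big\}.\]

\begin{cor}
Every finite metric space embeds, with distortion bounded by an absolute constant, into the finitely supported probability measures on $Q$ equipped with $\zeta_2$.
\end{cor}

\textit{Proof.} Embed the metric space isometrically in $\ell^\infty_m=E^*$, where $E=\ell^1_m$. For a point $\xi$, the functional $\xi\circ R_E$ is a finitely supported signed measure $\mu_\xi$ which annihilates affine functions. By Theorem \ref{main}, the supremum of $\int u\,d(\mu_\xi-\mu_{\xi'})$ over $|D^2u|\leq1$ lies between $C^{-1}\|\xi-\xi'\|$ and $C\|\xi-\xi'\|$. Add to each $\mu_\xi$ the same positive measure $\delta_0+\sum_{\xi'}|\mu_{\xi'}|$, and divide by the common total mass. \hfill$\square$

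\medskip
Let $(E_m)$ be a sequence of finite-dimensional normed spaces which is dense in the Banach--Mazur distance in every dimension, with each term repeated infinitely often. Put $C_\infty=(\bigoplus E_m)_{\ell^\infty}$. Johnson \cite{Joh} proved that the dual of every separable Banach space is isomorphic to a complemented subspace of $C_\infty$.

\begin{cor}
For every $d\geq2$, the space $W^{2,\infty}(\T^d)$ is isomorphic to $C_\infty$. In particular, it contains a complemented copy of the dual of every separable Banach space.
\end{cor}

\textit{Proof.} Take windows $\Phi_m$ of slope $0$ with disjoint images. The map
\[(v_m)\mapsto\sum_m(J_{E_m}v_m)^{\Phi_m}\]
is bounded from $C_\infty$ to $W^{2,\infty}(\T^2)$, because the series converges in $C^1$ and its partial sums have uniformly bounded Hessians. Each $R_{E_m}$ is a combination of point evaluations, so its bound extends to $W^{2,\infty}$ by mollification. Thus $u\mapsto(R_{E_m}u_{\Phi_m})_m$ is a bounded left inverse. Hence $C_\infty$ embeds complementably in $W^{2,\infty}(\T^d)$.

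Conversely, the sequence of Fej\'er means embeds $W^{2,\infty}(\T^d)$ into an $\ell^\infty$-sum of its finite-dimensional subspaces. The weak$^*$ limit along a free ultrafilter is a left inverse. That sum embeds complementably in $C_\infty$. Since $C_\infty\cong\ell^\infty(C_\infty)$, Pe\l czy\'nski's decomposition method gives the isomorphism. \hfill$\square$

\section{Remarks and open questions}

Corollary \ref{cotype} does not cover $k=1$, nor $k\geq3$ with $d=2$. The method says nothing about $C^1(\T^2)$, although the weight of Section 3 is paired only with the gradient of $u_y$. The reason is the first integral in Lemma \ref{osc}, which needs the bound on $u_{xx}$. It allows weights and test functions to oscillate in both variables, and this is what lets Lemma \ref{cell} accommodate graphs that are not planar.

We do not know whether the product of the norms of $J_E$ and $R_E$ in Theorem \ref{main} can be made arbitrarily close to $1$. Nor do we know the least degree of trigonometric polynomials, taken with the $C^2$ norm, at which a well complemented copy of $\ell^1_m$ appears.

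Finally, any finite family of differential operators with constant coefficients on $\T^2$ defines a space of smooth functions, see \cite{KMS}. Which of these spaces are locally universal?

\end{document}
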